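\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\vol}{\mathbf{vol}}
\newcommand{\ric}{\mathbf{Rc}}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\dev}{\mathbf{dev}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stability of Contact and Symplectic Structures]{Stability and Almost Volume Rigidity of Contact and Symplectic Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Cheeger-Colding stability theorem for symplectic and contact structures with compatible metrics, and a version for uniform limits of metrics which needs no curvature bound. It follows that a contact manifold of dimension at least five with positive Ricci curvature and almost maximal volume is the standard contact sphere. We also obtain almost rigidity theorems for the symplectic structure of $\CP^n$ and a finiteness theorem. No integrability is assumed.
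\end{abstract}

\maketitle

\section{Introduction}

By the Bishop inequality, a closed $m$-manifold with $\ric\geq m-1$ has at most the volume of the unit sphere. If the two volumes are almost equal, then the manifold is Gromov-Hausdorff close to the sphere \cite{Co1} and diffeomorphic to it \cite{ChCo1}. The last statement comes from the stability theorem of Cheeger and Colding: manifolds with a uniform lower Ricci bound which converge to a closed manifold of the same dimension are eventually diffeomorphic to it.

With this theory as background, Lee \cite{Le} proved sharp volume bounds for $K$-contact and symplectic manifolds and studied the case of equality. The next question is whether almost maximal volume determines the contact or symplectic structure. The Riemannian theory does not answer it. For instance, every sphere of odd dimension at least three carries non-standard contact structures. In this paper, we answer the question by proving the stability theorem itself in the symplectic and contact categories.

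All manifolds below are connected. A symplectic form $\omega$ and a metric $g$ are \emph{compatible} if each point has an orthonormal coframe in which $\omega=\sum_{j=1}^n e^{2j-1}\wedge e^{2j}$. Equivalently, $\omega=g(\cdot,\cJ\cdot)$ for an almost complex structure $\cJ$. A contact form $\eta$ and a metric $g$ are \emph{compatible, with rotation} $\theta$, if $\theta$ is a positive constant and each point has an orthonormal coframe in which
\[
\eta=e^0,\qquad d\eta=\theta\sum_{j=1}^n e^{2j-1}\wedge e^{2j}.
\]
Up to scaling, these are the contact metric manifolds of \cite{Bl,Le} and the compatible metrics of \cite{EKM1,EKM2}. Every symplectic or contact form has compatible metrics.

There are two model spaces. The first is the unit sphere $S^{2n+1}\subset\mathbb C^{n+1}$ with the form $\left<ix,dx\right>$, which has rotation $2$. Its contact structure descends to $S^{2n+1}/\Gamma$ whenever $\Gamma\subset U(n+1)$ is finite and acts freely. The second is $\CP^n$ with the Fubini-Study form $\omega_{FS}$ of holomorphic sectional curvature $4$. It has $\ric=2n+2$ and volume $\pi^n/n!$.

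\begin{thm}\label{main}
Let $(M_i,g_i)$ and $(X,g)$ be closed Riemannian manifolds of dimension $m$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\ric_{g_i}\geq -K$ and $(M_i,g_i)\to(X,g)$ in the Gromov-Hausdorff sense,
\item[(b)] $M_i=X$ and $g_i\to g$ in $C^0$.
\end{enumerate}
Then the following hold after passing to a subsequence.
\begin{enumerate}
\item If $\omega_i$ are symplectic forms compatible with $g_i$, then there are a symplectic form $\omega$ compatible with $g$ and diffeomorphisms $G_i:X\to M_i$ such that $G_i^*\omega_i\to\omega$ in $C^\infty$.
\item Let $\eta_i$ be contact forms compatible with $g_i$, with rotations $\theta_i$. If $m=3$, assume that $\theta_i$ is bounded. Then $\theta_i\to\theta\in(0,\infty)$, there is a contact form $\eta$ compatible with $g$ with rotation $\theta$, and every $(M_i,\ker\eta_i)$ is contactomorphic to $(X,\ker\eta)$.
\end{enumerate}
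\end{thm}

Nothing is assumed about the convergence of the forms or about the Nijenhuis tensors. The extra hypothesis in dimension three is necessary. Indeed, the forms $\cos(jz)dx+\sin(jz)dy$, $j\geq1$, are compatible with one flat metric on $T^3$, and they define pairwise non-isomorphic contact structures \cite{Ka}.

Even in case (b) the forms need not converge uniformly. Let $R:\Real\to SO(4)$ be smooth, equal to the identity on $[-1,\infty)$ and to complex conjugation on $(-\infty,-2]$. As $\eps\to0$, the pull-back of the Euclidean metric of $\mathbb C^2$ by $x\mapsto R(\eps\log|x|)x$ converges uniformly to the Euclidean metric. However, the standard symplectic form pulls back to its negative near the origin. So the theorem cannot be proved by interpolating linearly with the limit.

The first application is a contact sphere theorem.

\begin{thm}\label{sphere}
For each $n\geq2$ there is $\eps>0$ with the following property. Let $(M,\eta)$ be a closed contact manifold of dimension $2n+1$ with a compatible metric, and let $\tilde M$ be its universal cover. If
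\[
\ric\geq 2n\quad\text{and}\quad\vol(\tilde M)\geq(1-\eps)\vol(S^{2n+1}),
\]
then $M$ is contactomorphic to $S^{2n+1}/\Gamma$ for some finite $\Gamma\subset U(n+1)$ acting freely. The same holds for $n=1$, with $\eps$ depending on an upper bound for the rotation.
\end{thm}

The Reeb field is not assumed to be Killing. In dimension three, contact sphere theorems under pinching of the sectional curvature are due to Etnyre, Komendarczyk and Massot \cite{EKM1} and to Ge and Huang \cite{GeHu}. In higher dimensions, \cite{EKM2} estimates the size of Darboux balls, and He and Sun \cite{HeSu} treat Sasakian manifolds with positive transverse bisectional curvature. We know of no earlier version which uses only Ricci curvature and volume.

For the symplectic application, let $\cN(v)=(\nabla_v\cJ)v$ and let $H(v)$ be the sectional curvature of the plane spanned by $v$ and $\cJ v$. The conditions of \cite{Le} are that, for all unit vectors $v$,
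\begin{equation}\label{Lee}
H(v)-|\cN(v)|^2\geq4,\qquad \ric(v,v)-H(v)-|\cN(v)|^2\geq 2n-2.
\end{equation}
They imply $\vol(M)\leq\pi^n/n!$.

\begin{thm}\label{proj}
For each $n\geq1$ there is $\eps>0$ with the following property. Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$ with a compatible metric. Assume one of the following:
\begin{enumerate}
\item (\ref{Lee}) holds and $\vol(M)\geq(1-\eps)\pi^n/n!$,
\item $[\omega]/\pi$ is an integral class and $\ric\geq 2n+2-\eps$.
\end{enumerate}
Then $(M,\omega)$ is symplectomorphic to $(\CP^n,c\,\omega_{FS})$ for some $c>0$.
\end{thm}

For K\"ahler manifolds, almost rigidity of $\CP^n$ under a Ricci bound was proved by Liu in the appendix to \cite{Zh} and by Datar, Seshadri and Song \cite{DSS}. Those arguments use complex geometry and are not available here. A splitting theorem in the almost K\"ahler case was recently obtained in \cite{NNP}.

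The method also gives a finiteness theorem. We write $v_m$ for the volume of the unit ball in $\Real^m$.

\begin{thm}\label{finite}
For each $m$ there is $\delta>0$ with the following property. Fix $D>0$, and consider the closed Riemannian $m$-manifolds with
\[
\ric\geq-\delta,\qquad \vol B(x,1)\geq(1-\delta)v_m\ \text{ for all }x,\qquad \mathrm{diam}\leq D.
\]
The symplectic forms compatible with these metrics fall into finitely many classes up to diffeomorphism and deformation. If $m\geq5$, the compatible contact forms define finitely many contact manifolds up to contactomorphism.
\end{thm}

The constants $\eps$ and $\delta$ above come from compactness and are not explicit.

We smooth the metric by the Ricci flow, as in \cite{TiWa,CRX}, and let the form follow the Hodge heat flow. The difficulty is to keep the form non-degenerate. This is not a convex condition, and the curvature term in the equation is only known to be $o(1/t)$, which need not be integrable. We use instead that a $2$-form is compatible if its comass is at most one and its top power is the volume form. Both properties survive a blow-up limit, the first by convexity and the second by Stokes' theorem. This step is modelled on Reshetnyak's rigidity theorem for maps with almost orthogonal differential \cite{Re}.

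Section \ref{SForms} puts the symplectic and contact cases into a common form. Section \ref{SFlow} contains the facts about the Ricci flow. The main estimate is proved in Section \ref{SKey}, and Theorems \ref{main} and \ref{finite} follow in Section \ref{SMain}. Section \ref{SAlmost} identifies the limit space under the hypotheses of Theorem \ref{proj}. Theorems \ref{sphere} and \ref{proj} are proved in Section \ref{SEnd}. The appendix states the known results which we quote.

\section{Compatible Metrics and the Heat Flow of Forms}\label{SForms}

In this section, we fix the notation and prove two lemmas on limits of forms. Let $\Omega$ be a $2$-form on a Riemannian manifold $(N,h)$ of dimension $2k$. At each point, $\Omega=\sum_j\lambda_je^{2j-1}\wedge e^{2j}$ in some orthonormal coframe, with $\lambda_j\geq0$. Put
\[
\dev(\Omega,h)=\sup_N\max_j|\lambda_j-1|.
\]
If $\dev(\Omega,h)<1$, then $\Omega$ is non-degenerate. We call $\Omega$ compatible at a point if all $\lambda_j$ equal $1$ there. The maximum of $\Omega(e,e')$ over orthonormal pairs is $\max_j\lambda_j$, and $\Omega^k/k!=\pm(\prod_j\lambda_j)\vol$. So compatibility is equivalent to
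\begin{equation}\label{char}
|\Omega(e,e')|\leq1\ \text{ for all orthonormal }e,e',\qquad \Omega^k/k!=\pm\vol.
\end{equation}

For a symplectic manifold $(M,\omega)$ with a metric $g$, we take $N=M$, $h=g$, $\Omega=\omega$ and $\vartheta=0$. For a $1$-form $\eta$ on an odd-dimensional manifold $(M,g)$ and a constant $\theta>0$, we take
\begin{equation}\label{contact}
N=M\times S^1,\quad h=g+ds^2,\quad \Omega=ds\wedge\eta+\theta^{-1}d\eta,\quad\vartheta=-\theta\,ds.
\end{equation}
Here $\Omega$ is non-degenerate exactly when $\eta$ is contact. It is compatible with $h$ exactly when $\eta$ is compatible with $g$ with rotation $\theta$. In both cases $\vartheta$ is parallel and
\begin{equation}\label{twist}
d\Omega=\vartheta\wedge\Omega.
\end{equation}

Given a family of metrics, the \emph{heat equation} for a form $\alpha$ is
\[
\partial_t\alpha=-(dd^*+d^*d)\alpha,
\]
where $d^*$ is taken with respect to the metric at time $t$. If $\alpha$ is a solution, so is $d\alpha$. Let $M$ be closed and let $\omega(t)$, or $\eta(t)$, solve the heat equation for a family $g(t)$. Keep $\theta$ fixed. The associated form $\Omega(t)$ then solves the heat equation for $h(t)$ and satisfies (\ref{twist}). As long as $\Omega(t)$ is non-degenerate, we have a path of cohomologous symplectic forms, or a path of contact forms. By the theorems of Moser and Gray, the symplectomorphism or contactomorphism type is constant along it.

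\begin{lem}\label{reg}
Let $Y$ be a closed Riemannian manifold of dimension $2k$, or flat $\Real^{2k}$, or flat $\Real^{2k-1}\times S^1$. Let $\Omega(t)$, $0<t\leq\tau$, be a bounded non-degenerate solution of the heat equation for this fixed metric, satisfying (\ref{twist}) with $\vartheta$ parallel. Then $\Omega(t)$ is the heat flow of a bounded measurable form $\Omega_0$, and $\Omega(t)\to\Omega_0$ in $L^p_{loc}$ for all $p<\infty$.

If $\Omega_0$ is compatible almost everywhere, then it is smooth and $\Omega(t)\to\Omega_0$ in $C^\infty_{loc}$. If in addition $\vartheta=0$, then $\Omega_0$ is closed and coclosed.
\end{lem}

\begin{proof}
Take for $\Omega_0$ a weak limit of $\Omega(t')$ as $t'\to0$. The first assertion follows from uniqueness of bounded solutions and the continuity of the heat semigroup. Since the convergence is strong, the identities $d\Omega(t)^j=j\,\vartheta\wedge\Omega(t)^j$ pass to the limit in the sense of distributions. Orient $Y$ by $\Omega(t)^k$. If $\Omega_0$ is compatible, then $*\Omega_0=\Omega_0^{k-1}/(k-1)!$. Therefore
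\[
d\Omega_0=\vartheta\wedge\Omega_0,\qquad d*\Omega_0=(k-1)\,\vartheta\wedge*\Omega_0.
\]
This is a linear elliptic system with smooth coefficients, so $\Omega_0$ is smooth. The rest follows.
\end{proof}

\begin{lem}\label{pos}
Let $X$ be closed. Suppose that $\theta_i\to\theta\geq0$ and that the forms $ds\wedge\eta_i+\theta_i^{-1}d\eta_i$ on $X\times S^1$ converge smoothly to a non-degenerate form. Then $\theta>0$, and $\eta_i$ converges to a contact form.
\end{lem}

\begin{proof}
The limit is $ds\wedge\eta+\sigma$, where $\sigma$ is exact, $d\eta=\theta\sigma$, and $\eta\wedge\sigma^n$ is a volume form on $X$. If $\theta=0$, this volume form is exact, which is impossible.
\end{proof}

\section{On Ricci Flows from Almost Euclidean Metrics}\label{SFlow}

In this section, we isolate the properties of the smoothing metrics which are used later. Let $h_i(t)$, $0\leq t\leq T\leq1$, be smooth families of metrics on closed $m$-manifolds $N_i$. We call the sequence \emph{admissible} if the following hold, with constants independent of $i$.
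\begin{enumerate}
\item[(A1)] $|\partial_th_i+2\ric|\leq C$, and $\vol_{h_i(t)}\leq C\,\vol_{h_i(0)}$ as measures.
\item[(A2)] $|\nabla^j\Rm|+|\nabla^j\partial_th_i|\leq C_jt^{-1-j/2}$ for all $j\geq0$, and the injectivity radius of $h_i(t)$ is at least $\sqrt t/C$.
\item[(A3)] Let $x_i\in N_i$ and $0<t_i\to0$. Put $\tilde h_i(t)=t_i^{-1}h_i(t_it)$ and let $\tilde d_t$ be its distance. Then $(N_i,\tilde h_i(t),x_i)$, $0<t\leq1$, converges smoothly to static Euclidean space. Moreover, $\tilde d_0-\tilde d_1\to0$ uniformly on the pairs of points where one of the two is at most a given constant. Finally, the $\tilde h_i(0)$-volume of $\tilde d_0$-balls of any fixed radius $r$ tends uniformly to $v_mr^m$.
\end{enumerate}
Smooth convergence means that there are embeddings $\varphi_i$ of larger and larger balls of $\Real^m$, with $\varphi_i(0)=x_i$, such that $\varphi_i^*\tilde h_i(t)$ tends to the Euclidean metric in $C^\infty_{loc}(\Real^m\times(0,1])$. Time-independent families with uniformly bounded geometry are admissible.

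\begin{lem}\label{est}
Assume (A1) and (A2).
\begin{enumerate}
\item If a form $\alpha$ solves the heat equation and $|\alpha|\leq\Lambda$ on $[0,t_0]$, then $|\nabla^j\alpha|\leq C_j\Lambda t^{-j/2}$ on $(0,t_0]$.
\item If a function $u$ solves the heat equation and $|du|\leq2$ at $t=0$, then $|du|\leq C$, $|\partial_tu|\leq C/\sqrt t$ and $|u(t)-u(0)|\leq C\sqrt t$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement is the interior parabolic estimate on $[t/2,t]$ at scale $\sqrt t$, where (A2) controls all coefficients. For the second, the Bochner formula gives
\[
(\partial_t-\Delta)|du|^2=-2|\nabla^2u|^2-(\partial_th+2\ric)(\nabla u,\nabla u)\leq C|du|^2.
\]
So $du$ is bounded. Now apply the first statement to $du$.
\end{proof}

A sequence of closed Riemannian $m$-manifolds $(M_i,g_i)$ is \emph{almost Euclidean} if $\ric_{g_i}\geq-K$ for some $K\geq0$ and
\[
\lim_{r\to0}\ \liminf_{i\to\infty}\ \inf_{x\in M_i}\frac{\vol B(x,r)}{v_mr^m}=1.
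\]
By the Bishop-Gromov inequality, the volume ratio then tends to $1$ uniformly along any sequence of radii $r_i\to0$. The property is preserved by scaling the metrics up and by taking the product with a fixed circle. By Proposition \ref{limits}(1), it holds in case (a) of Theorem \ref{main}.

The next two propositions are close to results of Chen, Rong and Xu \cite{CRX}. We include proofs of the precise statements needed here.

\begin{prop}\label{adm}
After finitely many terms are discarded, the Ricci flows starting from an almost Euclidean sequence exist on a common interval and are admissible.
\end{prop}

\begin{proof}
Apply Proposition \ref{pseudo}(1) to $r^{-2}g_i$ with $r$ small. This gives a common interval on which $|\Rm|\leq1/t$ and balls of radius $\sqrt t$ have volume at least $ct^{m/2}$. It also shows that, for each $\alpha>0$, we have $|\Rm|\leq\alpha/t$ for all small $t$ and large $i$. So (A2) follows from Proposition \ref{pseudo}(2). The scalar curvature stays above $-mK$, so $\vol_{g_i(t)}\leq e^{mKt}\vol_{g_i(0)}$. This gives (A1).

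Consider the rescaled flows in (A3). They satisfy $|\Rm|\leq\alpha_i/t$ on $(0,L_i]$, with $\alpha_i\to0$ and $L_i\to\infty$. By Hamilton's compactness theorem \cite{Ha}, they subconverge to a complete flat static flow. The limit has Euclidean volume growth, so it is $\Real^m$. The statement about volumes at time $0$ was noted above.

By Proposition \ref{pseudo}(3), $\tilde d_1\geq\tilde d_0-C\sqrt{\alpha_i}$ everywhere. For the opposite inequality, suppose that $\tilde d_0(p_i,q_i)\to r$ and $\tilde d_1(p_i,q_i)\geq r+2\rho$ with $\rho>0$. The $\tilde d_1$-balls $B(p_i,r+\rho)$ and $B(q_i,\rho)$ are disjoint, and both lie in the $\tilde d_0$-ball about $p_i$ of radius $r+\rho+o(1)$. Their volumes at time $1$ tend to the Euclidean values. Since $\vol_{\tilde g_i(1)}\leq(1+o(1))\vol_{\tilde g_i(0)}$, we get $(r+\rho)^m+\rho^m\leq(r+\rho)^m$. This is a contradiction.
\end{proof}

\begin{prop}\label{diffeo}
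In case (a) of Theorem \ref{main}, let $g_i(t)$ be the Ricci flows. There are times $t_i\to0$ and, for large $i$, diffeomorphisms $F_i:M_i\to X$ such that $(F_i)_*g_i(t_i)\to g$ in $C^0$.

Suppose that $X$ is the unit sphere $S^m$ and that the Gromov-Hausdorff approximations are equivariant for groups $\Gamma_i$ acting isometrically on $M_i$ and on $S^m$. Then $F_i$ can be taken equivariant.
\end{prop}

\begin{proof}
Embed $X$ isometrically in some $\Real^q$, using the standard embedding for the sphere, and let $\Pi$ be the nearest point projection. Let $f_i:M_i\to X$ be Borel $\eps_i$-approximations with $0<\eps_i\to0$. Put $t_i=\eps_i$, so that $\eps_i=o(\sqrt{t_i})$. Fix a smooth function $\kappa\geq0$ supported in $(-1,1)$ with $\kappa(0)>0$, and define
\[
F_i(x)=\Pi\left(\frac{\int\kappa(d(x,y)^2/t_i)f_i(y)\,dy}{\int\kappa(d(x,y)^2/t_i)\,dy}\right).
\]
Here the distance and the measure are those of $g_i(t_i)$. This formula preserves equivariance.

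Take any $x_i\in M_i$, and let $\varphi_i$ be as in (A3). Along a subsequence, the maps $t_i^{-1/2}(f_i\circ\varphi_i-f_i(x_i))$ converge locally uniformly to a distance preserving map $A:\Real^m\to\Real^q$ with $A(0)=0$. So $A$ is linear, and its image is the limit of the tangent spaces $T_{f_i(x_i)}X$. The kernels converge smoothly to a radial kernel on $\Real^m$, and averaging against a radial kernel fixes linear maps. Hence
\[
t_i^{-1/2}(F_i\circ\varphi_i-f_i(x_i))\to A\quad\text{in }C^1_{loc}.
\]
As $x_i$ is arbitrary, $dF_i$ is uniformly close to an isometry from $g_i(t_i)$ to $g$, and $\sup|F_i-f_i|=o(\sqrt{t_i})$. In particular, $F_i$ is a covering map.

If $F_i(x_i)=F_i(y_i)$ with $x_i\neq y_i$ for infinitely many $i$, then $\tilde d_0(x_i,y_i)\to0$. By (A3), $\tilde d_1(x_i,y_i)\to0$ as well. This contradicts the $C^1$ convergence to the injective map $A$.
\end{proof}

\section{Propagation of Compatibility}\label{SKey}

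In this section, we prove that the heat flow keeps a form almost compatible for a time which does not depend on its derivatives.

\begin{thm}\label{key}
Let $h_i(t)$ be admissible on manifolds $N_i$ of dimension $2k$. Let $\Omega_i(t)$ solve the heat equation and satisfy $d\Omega_i=\vartheta_i\wedge\Omega_i$, where the $1$-forms $\vartheta_i$ are parallel and uniformly bounded for all $h_i(t)$. Assume that $\dev(\Omega_i(0),h_i(0))\to0$. Then for each $\eps>0$ there is $\tau>0$ such that, for all large $i$,
\[
\dev(\Omega_i(t),h_i(t))\leq\eps\quad\text{for }0\leq t\leq\tau.
\]
\end{thm}

\begin{proof}
Suppose that this fails for some $\eps\in(0,1/2)$. Along a subsequence, the deviation reaches $\eps$ for the first time at $t_i>0$, at a point $x_i$, and $t_i\to0$. Replace $h_i(t)$ and $\Omega_i(t)$ by $t_i^{-1}h_i(t_it)$ and $t_i^{-1}\Omega_i(t_it)$, for $0\leq t\leq1$. This preserves (A1), (A2), both equations for $\Omega_i$, and the deviation. Now $|\vartheta_i|\to0$, and Lemma \ref{est} gives
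\begin{equation}\label{bounds}
|\Omega_i|\leq C,\qquad|\nabla\Omega_i|\leq C/\sqrt t.
\end{equation}
Orient $N_i$ by $\Omega_i^k$. We may assume that the embeddings $\varphi_i$ in (A3) preserve orientation. Along a subsequence, $\varphi_i^*\Omega_i(t)$ converges smoothly to a closed, bounded, non-degenerate solution $\Omega(t)$ of the heat equation on $\Real^{2k}\times(0,1]$. The form $\Omega(1)$ is not compatible at the origin.

Let $\Omega_0$ be the initial value given by Lemma \ref{reg}. We will show that $\Omega_0$ is compatible almost everywhere. By the same lemma, $\Omega_0$ is then a bounded harmonic form on $\Real^{2k}$, hence constant. So $\Omega(1)=\Omega_0$ is compatible, which is a contradiction.

\smallskip
\emph{Step 1: test functions.} Fix $y_0\in\Real^{2k}$, an orthonormal basis $e_1,\dots,e_{2k}$ with dual coordinates $y^a$, and a function $0\leq\chi\in C_c^\infty(\Real)$. Constants may depend on these choices. By (A3), $\tilde d_0(\varphi_i(y),\varphi_i(y'))\to|y-y'|$ locally uniformly. Consider on $N_i$ the functions
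\[
\tilde d_0(\varphi_i(y_0),\cdot)\quad\text{and}\quad\tilde d_0(\varphi_i(-R_ie_a),\cdot)-R_i.
\]
If $R_i\to\infty$ slowly enough, their compositions with $\varphi_i$ converge locally uniformly to $|y-y_0|$ and $y^a$. Approximate them, with uniform error $o(1)$, by smooth functions $w_i(0)$ and $u_i^a(0)$ whose gradients have $h_i(0)$-norm at most $1+o(1)$. Let $w_i(t)$ and $u_i^a(t)$ be the corresponding solutions of the heat equation. They satisfy the estimates of Lemma \ref{est}(2).

It follows that $\chi(w_i(t))$ is supported in a $\tilde d_0$-ball about $x_i$ of bounded radius. By (A1) and (A3), this ball has bounded $h_i(t)$-volume for all $t$, and it lies in the image under $\varphi_i$ of a fixed ball.

\smallskip
\emph{Step 2: two almost conserved integrals.} Define
\[
\begin{split}
&I_i(t)=\int_{N_i}\chi(w_i)\,\Omega_i\wedge du_i^3\wedge\dots\wedge du_i^{2k},\\
&P_i(t)=\frac1{k!}\int_{N_i}\chi(w_i)\,\Omega_i^k.
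\end{split}
\]
We have
\[
\partial_t\Omega_i=-d(d^*\Omega_i)-d^*(\vartheta_i\wedge\Omega_i),\qquad\partial_t\,du_i^a=d(\partial_tu_i^a).
\]
By (\ref{bounds}) and Lemma \ref{est}(2), each of $d^*\Omega_i$, $d^*(\vartheta_i\wedge\Omega_i)$, $\partial_tu_i^a$ and $\partial_tw_i$ is bounded by $C/\sqrt t$. Differentiate $I_i$ and $P_i$ in $t$. In the terms containing $d(d^*\Omega_i)$ or $d(\partial_tu_i^a)$, use Stokes' theorem to move the outer $d$ to the other factors. This is harmless, because $d(\chi(w_i))$ and $d\Omega_i=\vartheta_i\wedge\Omega_i$ are bounded and the forms $du_i^b$ are closed and bounded. All norms here are taken at time $t$, so metrics at different times are never compared. By the volume bound of Step 1, $|I_i'|+|P_i'|\leq C/\sqrt t$. Hence
\begin{equation}\label{drift}
|I_i(t)-I_i(0)|+|P_i(t)-P_i(0)|\leq C\sqrt t.
\end{equation}

At time $0$ the form is almost compatible and the gradients have norm at most $1+o(1)$. Therefore
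\[
\begin{split}
&|\Omega_i\wedge du_i^3\wedge\dots\wedge du_i^{2k}|\leq1+o(1),\\
&\Omega_i^k/k!=(1+o(1))\,\vol_{h_i(0)}.
\end{split}
\]
By the last statement of (A3), the integral of $\chi(w_i(0))$ for $\vol_{h_i(0)}$ tends to $V:=\int\chi(|y-y_0|)\,dy$. Thus
\begin{equation}\label{initial}
\limsup_{i\to\infty}|I_i(0)|\leq V,\qquad\lim_{i\to\infty}P_i(0)=V.
\end{equation}

\smallskip
\emph{Step 3: the limit.} Along a subsequence, $u_i^a\circ\varphi_i$ and $w_i\circ\varphi_i$ converge smoothly for $t>0$ to solutions $u^a$ and $w$ of the Euclidean heat equation. They differ from $y^a$ and $|y-y_0|$ by at most $C\sqrt t$. Uniqueness of bounded solutions gives $u^a=y^a$. So (\ref{drift}) and (\ref{initial}) yield
\[
\begin{split}
&\left|\int\chi(w(t))\,\Omega(t)(e_1,e_2)\,dy\right|\leq V+C\sqrt t,\\
&\left|\frac1{k!}\int\chi(w(t))\,\Omega(t)^k-V\right|\leq C\sqrt t.
\end{split}
\]
Let $t\to0$. Since $\Omega(t)\to\Omega_0$ strongly,
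\[
\left|\int\chi(|y-y_0|)\,\Omega_0(e_1,e_2)\,dy\right|\leq V,\qquad\frac1{k!}\int\chi(|y-y_0|)\,\Omega_0^k=V.
\]
These hold for all $y_0$, $\chi$ and orthonormal pairs $e_1,e_2$. Shrinking the support of $\chi$ gives (\ref{char}) at every Lebesgue point of $\Omega_0$.
\end{proof}

The first consequence is that the rotation is automatically bounded in higher dimensions.

\begin{cor}\label{rot}
Let $m\geq5$ and let $\eta_i$ be contact forms compatible with $g_i$, with rotations $\theta_i$. Assume that $(M_i,g_i)$ is almost Euclidean, or that we are in case (b) of Theorem \ref{main}. Then $\theta_i$ is bounded.
\end{cor}

\begin{proof}
Suppose that $\theta_i\to\infty$ along a subsequence. The form $\theta_i\eta_i$ is compatible with $\theta_i^2g_i$ with rotation $1$. Let $\hat g_i(t)$ be the Ricci flow of $\theta_i^2g_i$ in the first case, and the constant family $\theta_i^2g$ in the second. Then $\hat g_i(t)+ds^2$ is admissible. For $t>0$ and any base points, $\hat g_i(t)$ converges to static $\Real^m$. In the first case, this is (A3) for the unscaled flows, with $t_i=\theta_i^{-2}$.

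Evolve $\theta_i\eta_i$ by the heat equation and form $\Omega_i(t)$ as in (\ref{contact}) with $\theta=1$. By Theorem \ref{key} and Lemma \ref{est}, a subsequence converges to a bounded non-degenerate solution $ds\wedge\eta(t)+d\eta(t)$ on $\Real^m\times S^1\times(0,\tau]$, whose deviation tends to $0$ as $t\to0$. By Lemma \ref{reg}, its initial value is smooth and compatible. So $\Real^m$ has a contact form compatible with the Euclidean metric. This contradicts Proposition \ref{const}(1).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{finite}}\label{SMain}

\begin{proof}[Proof of Theorem \ref{main}]
We treat both parts together, with the notation of Section \ref{SForms}. In the contact case, $\theta_i$ is bounded by hypothesis or by Corollary \ref{rot}, and we may assume that $\theta_i\to\theta\geq0$. Let $h$ denote $g$ in the symplectic case and $g+ds^2$ in the contact case.

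First, we move the forms to $X$. In case (a), evolve $g_i$ by the Ricci flow and $\Omega_i$ by the heat equation, and let $t_i$ and $F_i$ be given by Proposition \ref{diffeo}. By Proposition \ref{adm} and Theorem \ref{key},
\[
\sup_{0\leq t\leq t_i}\dev(\Omega_i(t),h_i(t))\to0.
\]
Let $\Omega_i'$ be the push-forward of $\Omega_i(t_i)$ by $F_i$, extended by the identity of $S^1$ in the contact case. Then $\dev(\Omega_i',h)\to0$. In case (b), the same is true with $F_i$ the identity and $\Omega_i'=\Omega_i$.

Next, let $\Omega_i'(t)$ be the heat flow of $\Omega_i'$ for the fixed metric $h$. By Theorem \ref{key}, it has deviation at most $1/2$ on some interval $[0,\tau]$ for large $i$. By Lemma \ref{est}, a subsequence converges smoothly for $0<t\leq\tau$ to a non-degenerate solution $\Omega(t)$. By Theorem \ref{key} again, $\dev(\Omega(t),h)\to0$ as $t\to0$. So Lemma \ref{reg} shows that $\Omega(t)$ converges smoothly to a compatible form $\Omega_0$ as $t\to0$. If $s_i\to0$ slowly enough, then
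\begin{equation}\label{conv}
\Omega_i'(s_i)\to\Omega_0\quad\text{in }C^\infty.
\end{equation}

In the symplectic case, $\omega=\Omega_0$ is symplectic and compatible with $g$. The two heat flows join $(F_i)_*\omega_i$ to $\Omega_i'(s_i)$ through cohomologous symplectic forms. Moser's theorem gives diffeomorphisms $G_i:X\to M_i$ with $G_i^*\omega_i=\Omega_i'(s_i)$.

In the contact case, write $\Omega_i'(s_i)=ds\wedge\eta_i'+\theta_i^{-1}d\eta_i'$. By Lemma \ref{pos}, $\theta>0$ and $\eta_i'$ converges smoothly to a contact form $\eta$. It is compatible with $g$ with rotation $\theta$, because $\Omega_0$ is compatible with $h$. The two heat flows join $(F_i)_*\eta_i$ to $\eta_i'$ through contact forms. For large $i$, the segment from $\eta_i'$ to $\eta$ also consists of contact forms. Gray's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We claim that the following holds for all small $\delta$. If a compatible structure satisfies the first two inequalities of the theorem, then its Ricci flow exists on $[0,\delta]$ and $\dev(\Omega(t),h(t))\leq1/2$ there. In the contact case, its rotation is also at most $1/\delta$. Indeed, counterexamples with $\delta_i\to0$ would form an almost Euclidean sequence, contradicting Proposition \ref{adm}, Corollary \ref{rot} or Theorem \ref{key}. Fix such a $\delta$ for which Proposition \ref{pseudo}(1) also applies with $\alpha=1$.

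At time $\delta$, the metrics have uniformly bounded geometry. By Lemma \ref{est}, the forms have uniformly bounded derivatives of all orders. The volumes are bounded in terms of $D$, by the Bishop inequality and (A1), so the diameters at time $\delta$ are bounded too. By Cheeger-Gromov compactness, any sequence in the class has a subsequence along which the forms $\Omega_i(\delta)$ converge smoothly, up to diffeomorphisms of $M_i$, to a non-degenerate form. In the contact case, Lemma \ref{pos} shows that the limit comes from a contact form. So infinitely many members of the sequence are equivalent in the sense of the theorem. Hence there are only finitely many classes.
\end{proof}

\section{The Almost Equality Case for $\CP^n$}\label{SAlmost}

In this section, we identify the limit space in the setting of Theorem \ref{proj}.

\begin{prop}\label{GH}
Let $(M_i,\omega_i,g_i)$ satisfy hypothesis (1) or (2) of Theorem \ref{proj} with $\eps=\eps_i\to0$. Then a subsequence converges to $\CP^n$ in the Gromov-Hausdorff sense.
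\end{prop}

\begin{proof}[Proof under hypothesis (1)]
We first recall the comparison behind the volume bound of \cite{Le}. Let $\gamma$ be a unit speed minimizing geodesic and let $E_2=\cJ\dot\gamma$. Then $\nabla_{\dot\gamma}E_2=\cN(\dot\gamma)$, which is orthogonal to $\dot\gamma$ and $E_2$. Choose an orthonormal frame $E_3,\dots,E_{2n}$ of $\{\dot\gamma,E_2\}^\perp$ with $\nabla_{\dot\gamma}E_a=-\left<E_a,\cN(\dot\gamma)\right>E_2$. By (\ref{Lee}), the index form $Q$ satisfies
\[
Q(fE_2)\leq\int(\dot f^2-4f^2),\qquad\sum_{a\geq3}Q(fE_a)\leq(2n-2)\int(\dot f^2-f^2).
\]
The first inequality gives $\mathrm{diam}\leq\pi/2$. Taking $f=\sin2t/\sin2r$ in the first and $f=\sin t/\sin r$ in the second, we get, for the distance $r$ from any point,
\begin{equation}\label{lap}
\Delta r\leq2\cot2r+(2n-2)\cot r.
\end{equation}
The right side is the value in $\CP^n$. So $\vol B(x,r)/V(r)$ is non-increasing and at most $1$, where $V(r)=v_{2n}\sin^{2n}r$.

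Since (\ref{Lee}) implies $\ric\geq2n+2$, a subsequence converges to a compact space $(X,d)$. By the volume hypothesis and Proposition \ref{limits}(1), every ball of radius $r\leq\pi/2$ in $X$ has Hausdorff measure $V(r)$. By Proposition \ref{limits}(3), $X$ is a topological manifold whose tangent cones are $\Real^{2n}$.

Let $k_t(r)$ be the heat kernel of $\CP^n$. It is decreasing in $r$, so (\ref{lap}) makes $k_t(d(x,\cdot))$ a subsolution of the heat equation on $M_i$. As in \cite{ChYa}, the heat kernel of $M_i$ is therefore at least $k_t(d(x,y))$. By Proposition \ref{limits}(2), the same holds on $X$. There both sides have integral $1$, so the heat kernel of $X$ equals $k_t(d(x,y))$.

Now compare the spectral expansions as $t\to\infty$. The first positive eigenvalue of $X$ is $4(n+1)$, and an orthonormal basis $\psi_1,\dots,\psi_q$ of its eigenspace satisfies
\[
\sum_a\psi_a(x)\psi_a(y)=c\left(\cos^2d(x,y)-\frac1{n+1}\right)
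\]
for some $c>0$. As in the theory of harmonic manifolds \cite{Sz}, consider the map $\Phi=(2c)^{-1/2}(\psi_1,\dots,\psi_q)$. It satisfies
\begin{equation}\label{chord}
|\Phi(x)-\Phi(y)|=\sin d(x,y).
\end{equation}
We identify $X$ with its image in $\Real^q$, on which $d$ is the induced length metric.

By (\ref{chord}), every minimizing geodesic is an arc of a circle of radius $1/2$. So if $d(x,y)=r$, then
\[
y-x=(\sin r\cos r)\,v+(\sin^2r)\,v',
\]
where $v$ is the initial velocity of a geodesic from $x$ and $|v'|=1$. Let $T_x$ be the closed cone generated by these velocities. Then $\mathrm{dist}(y-x,T_x)\leq|y-x|^2$, and $(X-x)/s$ converges to $T_x$ as $s\to0$. Thus $T_x$ is the tangent cone of the subset $X$ at $x$. It is isometric to $\Real^{2n}$, so it is a linear subspace. By Proposition \ref{reach}(1), $X$ is a $C^{1,1}$ submanifold.

The Laplacian of $X$ is then that of the induced Lipschitz metric $(g_{ab})$, and $\Delta\Phi=-4(n+1)\Phi$ weakly. Writing $X$ locally as the graph of a map $u$, this says that $g^{ab}\partial_a\partial_bu$ is a smooth function of the point, $u$ and $Du$. By Schauder theory, $X$ is smooth.

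Since the heat kernel of $X$ is $k_t(d(x,y))$, equality holds in (\ref{lap}) on small spheres. So $X$ is a harmonic manifold with the volume density of $\CP^n$. In particular, $\ric=2n+2$ and $\pi_1(X)$ is finite. By Proposition \ref{reach}(2), the universal cover is a rank one symmetric space, and the density identifies it as $\CP^n$. Finally, $\vol(X)=\vol(\CP^n)$, so $X=\CP^n$.
\end{proof}

\begin{proof}[Proof under hypothesis (2)]
Let $\mathcal P_i\to M_i$ be a circle bundle with fibers of length $2\pi$ and connection form $\eta_i$ satisfying $d\eta_i=2\omega_i$. Give it the metric $g_i+\eta_i^2$. Since $\omega_i$ is coclosed, O'Neill's formulas show that the Ricci tensor is $2n$ on the vertical line, is $\ric_{g_i}-2g_i$ on the horizontal space, and has no mixed terms. So $\ric\geq2n-\eps_i$ on $\mathcal P_i$. By integrality, $\vol(M_i)\geq\pi^n/n!$, and hence $\vol(\mathcal P_i)\geq\vol(S^{2n+1})$. The Bishop inequality and Proposition \ref{limits}(4) show that $\mathcal P_i\to S^{2n+1}$, with convergence of volumes.

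The circle actions are isometric, with unit speed and period $2\pi$. Along a subsequence, they converge to an action $e^{sA}$ on the sphere with period $2\pi$ and $|Ax|\leq1$. So the eigenvalues of $A$ lie in $\{0,\pm\sqrt{-1}\}$. The quotients $M_i$ converge to the orbit space without collapse, so $A\neq0$. By Proposition \ref{limits}(1), the orbit space has measure $\lim\vol(M_i)$, that is,
\[
\int_{S^{2n+1}}\frac{dx}{2\pi|Ax|}=\frac{\vol(S^{2n+1})}{2\pi}.
\]
Hence $|Ax|=1$ everywhere. The limit is the Hopf action, and its orbit space is $\CP^n$.
\end{proof}

\section{Proof of Theorems \ref{sphere} and \ref{proj}}\label{SEnd}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $M_i$ be counterexamples with $\eps_i\to0$, and with bounded rotations if $n=1$. Put $m=2n+1$ and let $\Gamma_i$ be the deck group of $\tilde M_i$. By Proposition \ref{limits}(4), $\tilde M_i\to S^m$.

By Proposition \ref{limits}(2), the eigenfunctions of $\tilde M_i$ with eigenvalues in $(0,m+1)$ span a space of dimension $m+1$ for large $i$. Suitable orthonormal bases $\Psi_i:\tilde M_i\to\Real^{m+1}$ converge uniformly to a multiple of the inclusion of $S^m$. The group $\Gamma_i$ acts orthogonally on this space. So $\Psi_i/|\Psi_i|$ are Gromov-Hausdorff approximations which are equivariant for representations $\Gamma_i\to O(m+1)$.

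Follow the proof of Theorem \ref{main} for $\tilde M_i$, with the equivariant diffeomorphisms $F_i$ of Proposition \ref{diffeo}. In particular, $\Gamma_i$ acts freely on $S^m$. By uniqueness, all the flows commute with $\Gamma_i$. So $(F_i)_*\eta_i$ is joined through invariant contact forms to the form $\eta_i'$ obtained from (\ref{conv}). The forms $\eta_i'$ converge smoothly to a contact form compatible with the round metric. By Proposition \ref{const}(2), the limit is $\left<Ax,dx\right>$ for an orthogonal complex structure $A$.

Let $\left<A_ix,dx\right>$ be the $L^2$ projection of $\eta_i'$ to the space of forms $\left<Bx,dx\right>$ with $B$ skew-symmetric. Then $A_i$ commutes with $\Gamma_i$ and $A_i\to A$. The same is true of the orthogonal complex structures
\[
J_i=A_i(-A_i^2)^{-1/2}.
\]
For large $i$, the segment from $\eta_i'$ to $\left<J_ix,dx\right>$ consists of invariant contact forms. By Gray's theorem, $M_i$ is contactomorphic to $S^m/\Gamma_i$ with the structure defined by $\left<J_ix,dx\right>$. Since $\Gamma_i$ lies in the unitary group of $J_i$, this is a contradiction.
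\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $M_i$ be counterexamples with $\eps_i\to0$. By Proposition \ref{GH} and Theorem \ref{main}, along a subsequence there are diffeomorphisms $G_i:\CP^n\to M_i$ such that $G_i^*\omega_i$ converges smoothly to a symplectic form $\omega$ compatible with the Fubini-Study metric. Such a form is harmonic and $b_2(\CP^n)=1$, so $\omega=\pm\omega_{FS}$. After composing with complex conjugation, we may take the sign to be positive. Then $[G_i^*\omega_i]=c_i[\omega_{FS}]$ with $c_i\to1$. For large $i$, the segment from $G_i^*\omega_i$ to $c_i\omega_{FS}$ consists of cohomologous symplectic forms. Moser's theorem gives a contradiction.
\end{proof}

\section{Appendix}

In this section, we state the results from the literature which were used above.

\begin{prop}\label{limits}
Let closed $m$-manifolds $M_i$ with $\ric\geq-K$ converge to a compact space $X$. Assume that their volumes are bounded below, which is automatic if $X$ is a smooth $m$-manifold.
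\begin{enumerate}
\item The volume measures converge to the Hausdorff measure $\mathcal H^m$ of $X$, and so do the volumes of balls \cite{Co2,ChCo1}.
\item The eigenvalues converge to those of $(X,d,\mathcal H^m)$. The heat kernels and, along a subsequence, orthonormal bases of eigenfunctions converge uniformly \cite{ChCo3,Di}.
\item If $\mathcal H^m(B(x,r))/v_mr^m\to1$ uniformly as $r\to0$, then all tangent cones are $\Real^m$ and $X$ is a topological manifold \cite{Co2,ChCo1}.
\item If $\ric\geq m-1-o(1)$ and $\vol(M_i)\to\vol(S^m)$, then $X=S^m$ \cite{Co1}.
\end{enumerate}
\end{prop}

\begin{prop}\label{pseudo}
Let $g(t)$ be the Ricci flow on a closed $m$-manifold.
\begin{enumerate}
\item For each $\alpha>0$ there is $\delta>0$ with the following property. If $g(0)$ has $\ric\geq-\delta$ and all its unit balls have volume at least $(1-\delta)v_m$, then the flow exists on $[0,\delta]$, $|\Rm|\leq\alpha/t$, and balls of radius $\sqrt t$ at time $t$ have volume at least $c(m)t^{m/2}$. This is Perelman's pseudolocality theorem \cite[10.1, 10.2]{Pe} combined with \cite[Theorem 1.1]{CaMo}; see also \cite{TiWa}.
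\item These two bounds imply $|\nabla^j\Rm|\leq C_jt^{-1-j/2}$ \cite{Sh} and that the injectivity radius is at least $\sqrt t/C$ \cite{CGT}.
\item If $|\Rm|\leq\alpha/t$, then $d_t\geq d_0-C(m)\sqrt{\alpha t}$ \cite[Lemma 8.3]{Pe}.
\end{enumerate}
\end{prop}

\begin{prop}\label{const}
The following hold (see also \cite[Chapter 7]{Bl}).
\begin{enumerate}
\item In dimension at least five, no contact form is compatible with a flat metric \cite{Bl76}.
\item If a contact form is compatible with a metric of constant positive curvature, then the structure is Sasakian up to scaling \cite{Ol,BlSh}. In particular, its Reeb field is a unit Killing field. On the unit sphere, the form is therefore $\left<Ax,dx\right>$ for an orthogonal complex structure $A$.
\end{enumerate}
\end{prop}

\begin{prop}\label{reach}
The following hold.
\begin{enumerate}
\item Let $X\subset\Real^q$ be closed, with tangent cones $T_x$. If $\mathrm{dist}(y-x,T_x)\leq C|y-x|^2$ for all $x,y\in X$, then $X$ has positive reach \cite[Theorem 4.18]{Fe}. A set of positive reach which is a topological manifold is a $C^{1,1}$ submanifold \cite{Fe,Ly}.
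\item A closed simply connected harmonic manifold is a rank one symmetric space \cite{Sz}.
\end{enumerate}
\end{prop}

\end{document}
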